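\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem,booktabs,hyperref}

\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{problem}{Open problem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\rV}{\mathrm{V}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\vac}{\mathsf{v}}
\newcommand{\nn}[1]{n_{\mathrm{#1}}}
\newcommand{\eps}{\epsilon}

\title{The nematic--columnar transition in hard rectangle systems on $\Z^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the gas of $l\times w$ hard rectangles on the square lattice, with both orientations allowed, passes from nematic to columnar order, for every width $w\ge2$ and all sufficiently large $l$.
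For fugacities $C/l\le z\le\exp(l/\log^5l)$, the periodic Gibbs measures are exactly the mixtures of $2w$ states.
Each state selects one orientation and one residue class of rows or columns, is invariant under translations along the long axes, and has exponentially decaying correlations.
For $Cl^{-2}\log l\le z\le c/l$, orientational symmetry is broken but no periodic Gibbs measure prefers a residue class.
The constants depend only on $w$, so the change occurs at packing fractions bounded away from $0$ and $1$ as $l\to\infty$, as predicted by Kundu and Rajesh.
The proof rests on an exact contour representation and does not use reflection positivity.
\end{abstract}

\section{Introduction}

Elongated hard particles can order without any attraction between them.
The first stage of this ordering, explained by Onsager~\cite{onsager}, is the \textit{nematic} phase, in which the particles share an orientation but no positional order.
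On further compression they may organize into rows while continuing to slide along them.
This is the \textit{columnar} phase.
It is too dense for a low-density expansion, and because of the sliding it is not a perturbation of any close-packed configuration.

\subsection{Background}

Hard $l\times w$ rectangles on $\Z^2$ are a standard model for this sequence of phases.
For $w\ge2$ and large aspect ratio, the simulations of Kundu--Rajesh~\cite{kr14,kr15} show an isotropic phase, a nematic phase, a columnar phase, and a phase without orientational order near close packing.
They predicted that the packing fraction at the nematic--columnar transition has a nontrivial limit as $l\to\infty$, about $0.73$ for $w=2$~\cite{krasym}.
Nath--Dhar--Rajesh~\cite{ndr} supported this with an approximate computation of the surface tension.

The rigorous results for this model stop at the nematic phase.
It was established for long rods ($w=1$) by Disertori--Giuliani~\cite{dg}, and for rectangles of aspect ratio at least $10^{72}$ by He~\cite{he}, who also uses the method of~\cite{dgj}.
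He singles out the nematic--columnar transition as a major open problem, and suggests the model with a single orientation as a first step.
Columnar order is known for $2\times2$ squares at high fugacity, by Hadas--Peled~\cite{hp}, and for attracting plaquettes in three dimensions, by He~\cite{hedisc}.
Both proofs use reflection positivity, which is not available for long rectangles.

\subsection{Method and main result}

We treat the model with both orientations directly.
Informally, we prove the following; the precise statements are Thms.~\ref{thm:col} and~\ref{thm:nem}.

\begin{theorem*}[Nematic--columnar transition]
For every $w\ge2$ there are $c,C>0$ such that the following holds for all large $l$.
If $Cl^{-2}\log l\le z\le c/l$, the model has orientational order and no columnar order.
If $C/l\le z\le\exp(l/\log^5l)$, it has exactly $2w$ periodic pure states, all of them columnar.
\end{theorem*}

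Thus, for $w\ge2$, the restriction $zl\ll1$ in the theory of the nematic phase cannot be improved in order of magnitude.

The columnar phase is a perturbation of independent one-dimensional gases, one in each row of width $w$.
The proof has three ingredients.
First, we join nearby collinear rectangles into \textit{strings} and sum over the sliding inside each string.
The weight of a long string is nearly independent of its length, and a random marking makes it exactly so.
This turns the gas into a contour model with positive weights and $2w$ ground states (Sec.~\ref{sec:rep}).
Second, we prove a Peierls estimate (Sec.~\ref{sec:peierls}).
A staggered stack of rectangles wastes little area, so there is no small parameter per rectangle.
We therefore compare weights with the probabilities of a random sweep, which loses nothing in the ordered regions and gains a fixed factor for each pair of rows ending against an obstacle.
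Third, we use a form of Pirogov--Sinai theory in which each phase measures perimeters in its own anisotropic norm (Sec.~\ref{sec:ps}).
This is what makes the threshold for $zl$ independent of $l$.

Several ideas are borrowed.
Ensembles take the place of ground states in~\cite{bkl}, and Jauslin--Lieb~\cite{jl} expand around one-dimensional systems with a long correlation length.
Our gas of strings resembles the polydisperse rods of~\cite{ivz}, and the marking is a form of Doeblin's splitting.
The induction in Sec.~\ref{sec:ps} follows the usual scheme~\cite{zah,fv}.
Sec.~\ref{sec:nem} uses the signed spins of~\cite{dg}.
Orientational order at these low densities is due to~\cite{dg,he}; what Sec.~\ref{sec:nem} adds is the exact vanishing of columnar order in every periodic state, up to $z=c/l$.

\subsection{Open problems}

We do not track the constants, and we prove nothing for $c/l<z<C/l$.
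In particular, we do not show that the transition occurs at a single point.

\begin{problem}
Prove that orientational order persists for $c/l<z<C/l$, and that columnar order appears at a single fugacity $z_c$, with $lz_c$ converging as $l\to\infty$.
\end{problem}

In the nematic range we rule out a preference for rows or columns, but we do not classify the Gibbs measures.
Finally, the predicted loss of orientational order near close packing is not addressed here.

\section{Preliminaries}

\subsection{Model and main result}

\paragraph{Elementary objects}
Fix integers $l>w\ge2$.
Distances on $\Z^2$ are in the sup norm, and two sites are \textbf{adjacent} if they are at distance $1$.
``Connected'' refers to this adjacency and ``nn-connected'' to nearest neighbors.
A \textbf{rectangle} with \textbf{anchor} $(x,y)$ is the set of sites $[x,x+l)\times[y,y+w)$ (horizontal) or $[x,x+w)\times[y,y+l)$ (vertical).
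Its \textbf{class} is $(\rH,y\bmod w)$ or $(\rV,x\bmod w)$, respectively.
A \textbf{lane} of class $(\rH,y\bmod w)$ is a strip $\Z\times[y,y+w)$, and its \textbf{slots} are the sets $\{x\}\times[y,y+w)$.
Vertical lanes and slots are defined by transposition $(x,y)\mapsto(y,x)$.

The positive constants $c,C$ depend only on $w$ and may change from line to line.
The constants $c',C'$ may also depend on $l$ and $z$.

\paragraph{Gibbs measures}
A \textbf{configuration} $\omega$ is a set of disjoint rectangles.
Gibbs measures at fugacity $z$ are defined by the DLR equations with weight $z$ per rectangle.
A measure is \textbf{periodic} if it is invariant under a full-rank lattice of translations.
For such a measure $\mu$, let $\theta_\mu(a)$ be the mean fraction of sites covered by rectangles of class $a$.
For $z>1/l$, define $\beta>0$ by
\begin{equation}\label{eq:beta}
z\sum_{j=0}^{l-1}e^{-\beta(l+j)/l}=1.
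\end{equation}
It increases with $z$, and $zl$ is comparable to $\beta e^\beta$ when $1\le\beta\le l$.

\paragraph{Main result}

\begin{theorem}[Columnar order]\label{thm:col}
For every $w\ge2$ there is $\beta_0$ such that, if $\beta_0\le\beta\le l/\log^4l$, then there are Gibbs measures $\mu^a$, one for each of the $2w$ classes $a$, with the following properties.
\begin{enumerate}[label=(\roman*)]
\item Translations and transposition permute the $\mu^a$ as they permute the classes.
In particular, $\mu^{(\rH,i)}$ is invariant under $\Z\times w\Z$.
\item Under $\mu^a$, each site is covered by a rectangle of class $a$ with probability $1-\beta^{-1}+O(\beta^{-2}+l^{-1})$, and by a rectangle of another class with probability at most $\beta^{-2}$.
\item Under $\mu^a$, covariances of local functions decay exponentially in the distance.
\item Every periodic Gibbs measure is a convex combination of the $\mu^a$.
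\end{enumerate}
\end{theorem}

\begin{theorem}[Nematic order]\label{thm:nem}
For every $w\ge2$ there are $c,C$ such that the following holds if $Cl^{-2}\log l\le z\le c/l$.
\begin{enumerate}[label=(\roman*)]
\item There is a translation-invariant Gibbs measure in which each horizontal rectangle is present with probability at least $z/2$, and each vertical one with probability at most $l^{-10}$.
\item For every periodic Gibbs measure $\mu$, both $\theta_\mu(\rH,i)$ and $\theta_\mu(\rV,i)$ are independent of $i$.
\end{enumerate}
\end{theorem}

The hypotheses of both theorems force $l$ to be large.
The packing fraction is at least $wc/2$ in Thm.~\ref{thm:nem}(i) at $z=c/l$, and at most $1-1/(2\beta_0)$ in Thm.~\ref{thm:col} at $\beta=\beta_0$.
Neither bound depends on $l$.

\subsection{Cluster expansion tools}

Consider polymers $D$ with complex weights $\zeta(D)$ and a symmetric, reflexive incompatibility relation $\not\sim$.
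A \textbf{cluster} is a finite set $X$ of polymers connected by $\not\sim$.
We write $X\not\sim D$ if a member of $X$ is incompatible with $D$, and we extend functions of polymers additively to clusters.

\begin{theorem}[Koteck\'y--Preiss~\cite{kp}]\label{thm:kp}
Suppose that $g_1,g_2\ge0$ satisfy
\[
\sum_{D'\not\sim D}|\zeta(D')|e^{g_1(D')+g_2(D')}\le g_1(D)\quad\text{for all }D.
\]
Then the partition function of any finite set of polymers equals $\exp\sum_X\Phi(X)$, with the sum over the clusters in that set.
Here $\Phi(X)$ depends only on the polymers of $X$ and their weights, and $\sum_{X\not\sim D}|\Phi(X)|e^{g_2(X)}\le g_1(D)$.
\end{theorem}

\begin{lemma}\label{lem:tree}
Let $f,g\ge0$ be functions on the vertices of a graph with $\sum_{v'\text{ neighbor of }v}f(v')e^{g(v')}\le g(v)$ for all $v$.
Then the sum of $\prod_{v'\in A}f(v')$ over finite connected sets $A\ni v$ is at most $f(v)e^{g(v)}$.
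\end{lemma}

\begin{proof}
Let $T_n(v)$ be the corresponding sum over trees of depth at most $n$ rooted at $v$.
Then $T_{n+1}(v)\le f(v)\prod_{v'}(1+T_n(v'))$, with $v'$ running over the neighbors of $v$.
The bound follows by induction.
\end{proof}

\subsection{Anisotropic contour models}\label{sec:ps}

For $U\subset\Z^2$, let $\partial U$ be the set of its sites adjacent to $U^c$, and let $U^\circ=U\setminus\partial U$.
Fix a finite set of \textbf{labels}, each of them horizontal or vertical.
For a horizontal label $a$, let $\per_a(U)$ count the nearest-neighbor pairs with exactly one site in $U$, with weight $1$ for horizontal pairs and $1/l$ for vertical pairs.
An \textbf{$a$-rectangle} is a rectangle with the orientation of $a$.
Following the sides of the boundary of a finite set $U$, one sees that
\begin{equation}\label{eq:cover}
\text{$\partial U+[-2l,2l]\times[-2w,2w]$ is covered by $C\per_a(U)$ $a$-rectangles.}
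\end{equation}
For vertical labels, transpose everything.

A \textbf{contour} $\gamma$ consists of a finite connected \textbf{support} $S$, a label $a(K)$ for each nn-component $K$ of $S^c$, and further data from a finite set depending on $S$.
It has a complex weight $W(\gamma)$ and size $\|\gamma\|=|S|/l$.
Its \textbf{type} is the label of the unbounded component, and its \textbf{hull} $D_\gamma$ is the complement of that component.
We use the standard facts that $\partial D_\gamma$ and each $\partial K$ are connected~\cite{timar}.

A set of contours is \textbf{matching} if the supports are at mutual distance at least $2$, and the remaining sites have a labeling which is constant on nn-components and agrees with each contour next to its support.
For finite $U$ with connected complement, let $Z^a(U)$ be the sum of $\prod W(\gamma)$ over matching sets with supports in $U^\circ$ and label $a$ at infinity.
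The hulls then lie in $U^\circ$ too.

We make three assumptions, with parameters $N\in\Z_{\ge1}$ and $\alpha,\delta\in(0,1]$.
\begin{enumerate}[label=(H\arabic*)]
\item The weights are invariant under a group of lattice isometries which acts transitively on the labels.
The group contains the translations by $N\Z^2$, and these fix the labels.
\item If a site with a horizontal (vertical) label has a horizontal (vertical) neighbor in $S$, then at least $l/5$ consecutive sites in that direction lie in $S$.
The squares of the $N\times N$ grid that contain two different labels have total area at most $w^2|S|$.
\item There is $\bar W\ge|W|$ such that, for every label $a$ and $a$-rectangle $r$,
\[
\sum_{\gamma\text{ of type }a:\ \partial D_\gamma\cap r\ne\emptyset}\bar W(\gamma)e^{100\alpha\|\gamma\|}\le\delta\alpha.
\]
\end{enumerate}
By (H2), $\sum_K\per_{a(K)}(K)\le24\|\gamma\|$.
The unbounded component contributes $\per_a(D_\gamma)$ to this sum.

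The polymers of type $a$ are the hulls of the contours of type $a$.
Two polymers $D,D'$ are compatible if they are at distance at least $2$, or $D'\subset D^\circ$, or $D\subset D'^\circ$.
Incompatible polymers have boundaries at distance at most $1$, so $\partial X=\bigcup_{D\in X}\partial D$ is connected for every cluster $X$.
With sums over the contours of type $a$ and hull $D$, put
\[
\zeta^a(D)=\sum_\gamma W(\gamma)\frac{\prod_{K\text{ bounded}}Z^{a(K)}(K)}{Z^a(D)},\qquad
\bar\zeta^a(D)=\sum_\gamma\bar W(\gamma)e^{\alpha\|\gamma\|}.
\]
Decomposing according to the outermost contours and iterating shows that $Z^a(U)$ is the partition function of the polymers $D\subset U^\circ$, provided that the denominators do not vanish.

\begin{proposition}\label{prop:ps}
There is $\delta_0=\delta_0(w)>0$ such that (H1)--(H3) with $\delta\le\delta_0$ imply the following.
\begin{enumerate}[label=(\alph*)]
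\item No $Z^a(U)$ vanishes, and the fraction in the definition of $\zeta^a$ has modulus at most $e^{\alpha\|\gamma\|}$.
For every $a$-rectangle $r$, polymer $D$ and site $v$,
\begin{align}
\sum_{X:\,\partial X\cap r\ne\emptyset}|\Phi(X)|e^{2\alpha\per_a(X)}&\le\delta\alpha,&
\sum_{X\not\sim D}|\Phi(X)|&\le\alpha\per_a(D),\label{eq:kp1}\\
\sum_{X:\,v\in\bigcup X}|\Phi(X)|e^{\alpha\per_a(X)}&\le2\delta,&
\sum_{D'\ni v}\bar\zeta^a(D')e^{3\alpha\per_a(D')}&\le2\delta.\label{eq:kp2}
\end{align}
\item Suppose that $W\ge0$.
For finite $V$, let $\nu^a_V$ be the law proportional to $\prod W(\gamma)$ on matching sets with hulls in $V$ and label $a$ at infinity.
As $V\uparrow\Z^2$, it converges locally to a law $\nu^a$.
Under $\nu^a$, each site lies in finitely many hulls, and in none with probability at least $1-2\delta$.
Events in two boxes of side $n$ at distance at least $n$ have covariance at most $C'e^{-c'n}$ in absolute value.
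\end{enumerate}
\end{proposition}

\begin{proof}[Proof of (a)]
We prove the bound on the fraction by induction on $|D_\gamma|$.
Suppose that it holds for hulls of at most $n$ sites, and give all larger polymers weight zero.
The resulting weights are bounded by $\bar\zeta^a$, and (H3) gives
\begin{equation}\label{eq:zeta}
\sum_{D:\,\partial D\cap r\ne\emptyset}\bar\zeta^a(D)e^{4\alpha\per_a(D)}\le\delta\alpha.
\end{equation}
Adjoin each $a$-rectangle $r$ as a polymer of weight zero, incompatible with the polymers whose boundary meets it, and put $g_1(r)=\delta\alpha$.
By~\eqref{eq:cover} and~\eqref{eq:zeta}, Thm.~\ref{thm:kp} applies with $g_1=\alpha\per_a$ and $g_2=2\alpha\per_a$ on the other polymers.
This gives~\eqref{eq:kp1} for the truncated weights.

Spread each $\Phi(X)$ evenly over the $a$-rectangle anchored at the lexicographically first site of $\partial X$.
Let $\pi_a(v)$ be the total received by $v$.
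Then $\pi_a$ is $N\Z^2$-periodic and $|\pi_a|\le\delta\alpha/(lw)$.
Let $\hat Z^a(U)$ be the truncated partition function.
If $\partial X$ avoids the set in~\eqref{eq:cover}, then $X$ contributes equally to $\log\hat Z^a(U)$ and to $\sum_U\pi_a$.
Hence
\begin{equation}\label{eq:surface}
\Big|\log\hat Z^a(U)-\sum_{v\in U}\pi_a(v)\Big|\le C\delta\alpha\per_a(U).
\end{equation}
Taking $U$ to be a large box and using (H1), we see that the mean of $\pi_a$ does not depend on $a$.

Now let $\gamma$ have type $a$ and $|D_\gamma|=n+1$.
The truncation does not affect the partition functions in its fraction.
By~\eqref{eq:surface}, the logarithm of the fraction is within $C\delta\alpha\|\gamma\|$ of
\[
\sum_K\sum_{v\in K}\big(\pi_{a(K)}(v)-\pi_a(v)\big)-\sum_{v\in S}\pi_a(v).
\]
Since the means agree, an $N\times N$ grid square $Q$ with a single label contributes at most $2|Q\cap S|\delta\alpha/(lw)$ to the double sum.
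The other squares are controlled by (H2).
The total is at most $C\delta\alpha\|\gamma\|\le\alpha\|\gamma\|$ in modulus, which closes the induction and proves~\eqref{eq:kp1}.

For~\eqref{eq:kp2}, cover a ray from $v$ along the axis of $a$ by consecutive $a$-rectangles $r_0,r_1,\dots$.
If $D\ni v$ and the last site of $D$ on the ray lies in $r_j$, then $\partial D$ meets $r_j$ and $\per_a(D)\ge j$.
Now use~\eqref{eq:kp1}, \eqref{eq:zeta} and $\alpha\sum_{j\ge0}e^{-\alpha j}\le2$.
\end{proof}

\begin{proof}[Proof of (b)]
To sample $\nu^a_V$, sample the gas of polymers contained in $V$, keep the maximal ones, and fill them independently according to their weights.
In the polymer gas, the probability that the polymers meeting a finite set $A$ are exactly a given compatible collection $D_1,\dots,D_j$ is
\begin{equation}\label{eq:corr}
\prod_i\zeta^a(D_i)\,\exp\Big(-\sum\Phi(X)\Big).
\end{equation}
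The sum is over the clusters in $V$ having a member that meets $A$ or is incompatible with some $D_i$.
By (a), this converges as $V\uparrow\Z^2$.
A polymer $D$ is present with probability at most $\zeta^a(D)$.
So~\eqref{eq:kp2} gives the statement on hulls, with exponential tails for their diameters, uniformly in $V$.
For two boxes at distance at least $n$, discard the event that a polymer of diameter at least $n/4$ meets one of them.
Then~\eqref{eq:corr} for their union factorizes, up to clusters of diameter at least $n/3$ that come within distance $n$ of the first box.
Their sum is exponentially small by~\eqref{eq:kp2}.
\end{proof}

\section{Contour representation}\label{sec:rep}

In this section, we rewrite the dense gas as a contour model.
Throughout Secs.~\ref{sec:rep}--\ref{sec:col} we assume that $\beta_0\le\beta\le l/\log^4l$, with $\beta_0$ as large as the estimates require.
Put
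\[
\lambda=\frac\beta l,\qquad q=e^{-\lambda/w},\qquad p=zq^{lw}=\frac{1-e^{-\lambda}}{1-e^{-\beta}},\qquad L=\lceil\beta^3\rceil l,\qquad\kappa=e^{-\sqrt\beta}.
\]
Weight $z$ per rectangle is equivalent to weight $p$ per rectangle and $q$ per vacant site.

\subsection{The one-dimensional gas}

By~\eqref{eq:beta}, $\Prob(G=j)=pe^{-\lambda j}$, $0\le j<l$, defines a random gap $G$.
Let $u(n)$ be the probability that a renewal process started at $0$, with steps distributed as $l+G$, visits $n$.
Its mean step is
\begin{equation}\label{eq:m}
m=l+\lambda^{-1}+O(1+le^{-\beta}).
\end{equation}

\begin{lemma}\label{lem:renewal}
For $n\ge L/2$, we have $|mu(n)-1|\le\kappa^{2n/L}$.
\end{lemma}

\begin{proof}
For $n\ge1$ we have $u(n)=\E\,u(n-l-G)\le p$, because $l$ consecutive sites contain at most one renewal.
Let $\operatorname{osc}(n)$ be the oscillation of $u$ on $[n,\infty)$.
By the same recursion, it is attained on $[n,n+2l)$.

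The sum $Y_j$ of $j$ steps has a log-concave law with variance at least $cj/\lambda^2$.
This law is therefore unimodal, with atoms at most $C\lambda/\sqrt j$.
A shift by less than $2l$ changes it by at most $C\beta/\sqrt j$ in total variation, which is at most $1/2$ for some $j\le C\beta^2$.
Writing $u(n')=\E\,u(n'-Y_j)$, we get $\operatorname{osc}(n+2lj)\le\operatorname{osc}(n)/2$.
Since $u(n)\to1/m$ by the renewal theorem and $mp\le C\beta$, it follows that $|mu(n)-1|\le C\beta e^{-c\beta n/L}$.
\end{proof}

\subsection{Strings and envelopes}

A rectangle of a configuration is \textbf{pure} if it is at distance more than $l$ from all perpendicular ones.
Two pure rectangles in the same lane are \textbf{linked} if fewer than $l$ slots separate them.
A \textbf{string} is a maximal chain of linked rectangles, possibly a single rectangle.
Its \textbf{envelope} is the union of its rectangles and the gaps between them.
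An envelope is pure if it is at distance more than $l$ from all perpendicular envelopes.
A family of disjoint lane segments of length at least $l$ is \textbf{admissible} if
\begin{enumerate}[label=(A\arabic*)]
\item every segment longer than $l$ is pure, and
\item two pure segments in the same lane are separated by at least $l$ slots.
\end{enumerate}

\begin{lemma}\label{lem:env}
The envelopes of a configuration form an admissible family.
Conversely, fill each segment of an admissible family from end to end with rectangles, leaving gaps shorter than $l$.
The result is a configuration with exactly these envelopes.
\end{lemma}

\begin{proof}
The distance between two product sets is the larger of the distances between their projections.
As the gaps are shorter than $l$, two perpendicular filled segments are within distance $l$ if and only if two of their rectangles are.
So purity does not depend on the fillings, and perpendicular envelopes are disjoint.
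Parallel envelopes are disjoint because no rectangle fits in a gap.
The rest follows from the definition of a link.
\end{proof}

The fillings of an envelope of length $n$ have total weight $pu(n-l)$.
Under the normalized weights, the anchors form the renewal process conditioned on its first and last points.

\subsection{Cores and contours}

We \textbf{mark} the envelopes independently.
For an envelope of finite length $n$, call $j\ge1$ available if $(j+1)L<n$.
Each available $j$ is chosen with probability
\[
\frac{(1-\kappa)\kappa^{j-1}}{mu(n-l)}.
\]
The first $jL$ slots, in the direction of increasing coordinate, then form the \textbf{head}.
The last $L$ slots form the \textbf{tail}, and the rest form the \textbf{core}.
With the remaining probability the envelope has no core.
If $J\ge1$ is the largest available index, then $|mu(n-l)-1|\le\kappa^J$ by Lem.~\ref{lem:renewal}, so this remaining probability lies in $[0,2\kappa^J]$.
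An infinite envelope always has a core.
If it has a first slot, it has a head whose index has law $(1-\kappa)\kappa^{j-1}$.
If it has a last slot, it has a tail.

Heads, tails and envelopes without a core are called \textbf{pieces}.
For every envelope and integer $k\ge3$,
\begin{equation}\label{eq:piece}
\Prob(\text{it has a piece longer than }kL)\le4\kappa^{k-1}.
\end{equation}
Give weight $p(1-\kappa)\kappa^{j-1}$ to a head of index $j$, weight $1/m$ to a tail, and weight $pu(n-l)\Prob(\text{no core})$ to an envelope without a core.
For a finite envelope, the product of these weights is $pu(n-l)$ times the probability of its mark.
Thus cores carry no weight.

The \textbf{defect set} of a marked admissible family is the complement of its cores.
We label each core site by the class of its envelope.
Adjacent core sites have the same label.
Indeed, their envelopes are parallel by (A1), and they extend beyond the cores, so they coincide or touch along a long side.

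A \textbf{contour} is a marked admissible family whose defect set $S$ is finite, nonempty and connected.
Its weight $W(\gamma)\ge0$ is the product of the weights of its pieces, times $q$ for each site outside the envelopes.

\begin{lemma}\label{lem:factor}
Marked admissible families whose defect set has only finite components correspond bijectively to matching sets of contours, together with their labelings.
\end{lemma}

\begin{proof}
Let $S$ be a defect component and $K$ an nn-component of $S^c$.
The set $\partial K$ is connected and consists of core sites, so it has a single label $a(K)$.
Cores consist of whole slots, so $K$ is a union of slots of class $a(K)$.
Covering each $K$ by cores of this class gives a family with defect set $S$.
Conversely, we superpose a matching set by keeping all its pieces and covering the complement of the supports by cores.

To see that both operations preserve admissibility, we show that any violation is visible from a single defect component and the labels next to it.
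If (A1) fails, take a site of a segment longer than $l$ and a site of a perpendicular segment, within distance $l$ and spanning a minimal box.
Any other core site in the box would give a smaller such pair.
The two sites are not neighboring core sites either, since their orientations differ.
So both lie in, or next to, a single defect component.
If (A1) holds, a box spanned by sites of perpendicular segments within distance $l$ contains no core site, so purity is decided inside each component.
Finally, a gap violating (A2) meets no segment, so its two ends lie in one component.
\end{proof}

This contour model satisfies (H1) with $N=w$, since the construction commutes with all translations and with transposition.
It satisfies (H2), because a core ends only at a head or a tail, and a $w\times w$ square with two labels meets $S$.

\section{Peierls estimates for the contour model}\label{sec:peierls}

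In this section, we verify (H3) with some room to spare.

\begin{proposition}\label{prop:peierls}
Let $\alpha=\beta^{-10}$.
For every class $a$ and $a$-rectangle $r$,
\[
\sum_{\gamma\text{ of type }a:\ \partial D_\gamma\cap r\ne\emptyset}W(\gamma)e^{101\alpha\|\gamma\|}\le e^{-c\log^2\beta}\le\beta^{-3}\alpha.
\]
\end{proposition}

\subsection{Setup}

We may assume that $a$ is horizontal.
It suffices to bound, uniformly, the sum over contours supported in a fixed box.
Let $\Lambda$ be a much larger box made of slots of class $a$.

We first put the rectangles back into the envelopes.
In each lane of class $a$ meeting $\Lambda$, call the first rectangle anchored in $\Lambda$ the \textbf{seed}, and the first one anchored to the right of $\Lambda$ the \textbf{terminal}.
Let $\Pi$ be the law of the seeds under independent stationary renewal processes.
Let $E$ be an admissible family whose ends and uncovered sites lie deep inside $\Lambda$, with class $a$ at infinity.
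Its weight, summed over all marks, is
\begin{equation}\label{eq:seed}
\sum_\omega\Pi(\text{seeds of }\omega)\,p^{|\omega|}q^{\vac(\omega)}.
\end{equation}
Here $\omega$ runs over the fillings of $E$ from the seeds to the terminals, $|\omega|$ counts the rectangles other than the seeds, and $\vac(\omega)$ counts the vacant sites in between.
Indeed, a finite envelope contributes $pu(n-l)$.
One coming from $-\infty$ contributes $1/m$, by stationarity.
One going to $+\infty$ contributes $p$, and a whole lane contributes $1$.
To make the definitions below everywhere, we continue $\omega$ outside this region by abutting rectangles of class $a$.

Let $\eps\in(0,1/4]$ be a constant depending on $w$, fixed in the proof of Lem.~\ref{lem:main}.
Put
\[
M=\lceil\log^2\beta\rceil,\qquad h=Mw,\qquad d=\lfloor l/20\rfloor,\qquad s=\lfloor\eps/\lambda\rfloor.
\]
Since $\log^4\beta\le1/\lambda=l/\beta$, both $s/(h\log\beta)$ and $d/s$ tend to infinity with $\beta_0$.
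Until $\eps$ is fixed, the constants $c,C$ do not depend on it.
We state definitions for horizontal objects and obtain the vertical ones by transposition.
All counts $n_\bullet$ include both orientations.

\subsection{Squares and cells}

\paragraph{Squares}
Partition $\Z^2$ into $s\times s$ \textbf{squares}.
A square has type $\rH$ if a horizontal envelope \textit{crosses} it, that is, contains one of its rows.
It has type $\rV$ if a vertical envelope contains one of its columns, and type $0$ otherwise.
No square has both types.
Let $T_\rH$ be the union of the squares of type $\rH$.
Each maximal horizontal interval of such squares has length at least $l-2s$, and its rightmost square is called a \textbf{wall}.
In each row of squares, these intervals have equally many left and right ends.

A square is \textbf{empty} if it meets no envelope.
It is \textbf{special} if it has type $0$ or is adjacent to a square of another type.
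Write $\nn{wall}$, $\nn{emp}$, $\nn{sp}$ for the corresponding numbers.

A square outside $T_\rH$ that meets a horizontal envelope lies next to an end of one of the intervals.
Let $\vac_\rH$ be the number of sites of $T_\rH$ not covered by horizontal rectangles.
Then
\begin{equation}\label{eq:vac}
\vac\ge\vac_\rH+\vac_\rV+s^2\nn{emp}-2s^2\nn{wall}.
\end{equation}
For the same reason, at most $\nn{emp}+2\nn{wall}$ squares have type $0$.
A side shared by squares of types $\rH$ and $\rV$ is an end of an interval of one of the two types.
Hence
\begin{equation}\label{eq:sp}
\nn{sp}\le C(\nn{wall}+\nn{emp}).
\end{equation}

\paragraph{Cells}
Partition $\Z^2$ also into horizontal \textbf{cells} of width $d$ and height $h$.
Distances between cells are measured in cells.
For a cell $F$, put
\[
F^+=F+[-3l,3l]\times[-h,h],\qquad F^{++}=F+[-6l,6l]\times[-3h,3h].
\]
The cell is \textbf{quiet} if $F^+\subset T_\rH$, all horizontal rectangles meeting $F^+$ have the same class, and every horizontal segment of $l$ sites in $F^+$ meets one of them.
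It is \textbf{active} if $F^+$ meets $T_\rH$ and it is not quiet.
An active cell is
\begin{itemize}
\item a \textbf{ledge} if $F^{++}\cap T_\rH$ is not a union of columns of $F^{++}$;
\item otherwise \textbf{loose} if at least $d$ sites of $F^{++}\cap T_\rH$ are not covered by horizontal rectangles;
\item otherwise \textbf{tight}.
\end{itemize}
A tight cell at distance more than $400$ from all ledges and loose cells is \textbf{jammed} if either
\begin{enumerate}[label=(J\arabic*)]
\item $F^{++}\subset T_\rH$, or
\item $F$ meets the last column of a wall, and all rows of $F$ are rows of that wall.
\end{enumerate}
Write $\nn{act}$, $\nn{led}$, $\nn{lo}$, $\nn{jam}$ for the corresponding numbers.

\begin{lemma}\label{lem:count}
We have $\nn{led}\le C\nn{sp}$, and
\[
M\nn{act}\le C(M\nn{lo}+M\nn{jam}+s\nn{sp}),\qquad s\nn{wall}\le CM(\nn{lo}+\nn{jam}).
\]
\end{lemma}

\begin{proof}
If $F$ is a ledge, then $F^{++}$ meets the top or bottom row of a special square.
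This gives the first bound.
An active cell is jammed, or is within distance $400$ of a ledge or loose cell, or has $F^{++}$ meeting a special square.
Each special square accounts for at most $Cs/h$ cells of the last kind, which gives the second bound.

Finally, at least $s/(2h)$ cells meet the last column of a given wall more than $500h$ rows away from its top and bottom.
They are active, they are at distance more than $400$ from all ledges, and different walls give different cells.
Each of them is jammed or within distance $400$ of a loose cell.
\end{proof}

Let $F$ be tight.
Call a column of $F^{++}$ \textbf{full} if horizontal rectangles cover it.
These rectangles are stacked, so they have a common class.
Fewer than $d$ columns of $F^{++}\cap T_\rH$ fail to be full, and a horizontal rectangle lies in $T_\rH$ except within distance $s$ of its ends.
Therefore
\begin{equation}\label{eq:same}
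\text{horizontal rectangles that meet $3d$ common columns of $F^{++}$ have the same class.}
\end{equation}
The \textbf{class} of a quiet cell is the one in its definition.
The class of a tight cell is that of the horizontal rectangles anchored in it, if there are any; it is well defined by~\eqref{eq:same}.
If two vertically neighboring cells both have a class, the classes agree.
This follows from~\eqref{eq:same} if both are tight, and from the definition if one is quiet.

\subsection{Comparison with a random sweep}

\begin{lemma}\label{lem:main}
Fix the seeds, the set of active cells and the set of special squares.
The sum of $p^{|\omega|}q^{\vac(\omega)}$ over all $\omega$ with these data is at most $\exp(-cM\nn{act}-cs\nn{sp})$.
\end{lemma}

We begin by deciding which vacant sites pay for which rectangles.
A cell is \textbf{free} if it is within distance $200$ of a ledge or loose cell.
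A site $(x,y)$ is a \textbf{trial site} if its cell is not free and has class $(\rH,y\bmod w)$, and if the horizontal rectangle anchored at $(x,y)$ would cross only squares of type $\rH$.
Its slot is $\{x\}\times[y,y+w)$.
Every horizontal rectangle of $\omega$ is anchored in a free cell or at a trial site.
Distinct trial sites have disjoint slots, since the classes of vertically neighboring cells agree.

A site is \textbf{charged} if it lies in the slot of a trial site, and that slot meets no horizontal rectangle of $\omega$.
At most $s^2\nn{wall}$ charged sites lie outside $T_\rH$.
A site of $T_\rH$ is \textbf{wasted} if it is neither charged nor covered by a horizontal rectangle.
If $F$ is loose, then no site of $F^{++}$ is charged, so at least $d$ of them are wasted.

\begin{lemma}\label{lem:stack}
The rows of a jammed cell $F$ contain a stack of at least $M-1$ rectangles of one class, in consecutive lanes, anchored in $F^{++}$ within three consecutive columns of cells.
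If the abscissas of two consecutive rectangles of the stack differ by $\Delta$, then their two lanes contain at least $\Delta-s$ wasted sites of $F^{++}$.
\end{lemma}

\begin{proof}
In both cases we choose a full column $x_0$ and take the rectangles that cross it within the rows of $F$.
They will all end within $2d$ columns of $x_0$, which locates their anchors.

\textit{Case (J1).}
As $F$ is tight but not quiet, rectangles of two classes meet $F^+$.
Each of them meets a full column.
So there are consecutive full columns $x_0<x_1$ of different classes, within $4l$ of $F$, and $x_1-x_0\le d$.
The stack ends before $x_1$, and the rectangles covering column $x_1$ are anchored in $(x_0,x_1]$.
By~\eqref{eq:same}, every horizontal rectangle that meets $F^{++}$ and is anchored within $d$ columns of $(x_0,x_1)$ has the class of $x_1$.
The cells meeting these intermediate columns within $w$ rows of $F$ are not quiet.
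So their trial sites also have the class of $x_1$.

Take two consecutive rectangles of the stack.
Consider the $\Delta$ sites which lie beyond the end of one of them and along the long side of the other.
A slot of the class of $x_1$ containing such a site overlaps the other rectangle.
Hence these sites are neither covered by horizontal rectangles nor charged.

\textit{Case (J2).}
Let $x_1$ be the first column to the right of the wall, and let $x_0$ be the last full column before it.
Again $x_1-x_0\le d$.
The square to the right of the wall is not of type $\rH$, so the stack ends before $x_1+s$.
For the same reason, no horizontal rectangle and no slot of a trial site meeting the rows of $F$ starts in a column of $(x_0,x_1)$.
Thus all sites between the end of a rectangle of the stack and column $x_1$ are wasted.
For the member of a pair that ends first, there are at least $\Delta-s$ of them.
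\end{proof}

\begin{proof}[Proof of Lem.~\ref{lem:main}]
\textit{The plan.}
By a fixed rule, select a maximal set of jammed cells at mutual distance more than $400$.
For each of them, group the lanes of its stack into at least $M/3$ disjoint \textbf{pairs} of consecutive lanes, and call its three columns of cells the \textbf{window}.
The \textbf{plan} of $\omega$ records the following, for both orientations:
\begin{itemize}
\item the types of all squares and the classes of all cells;
\item which active cells are ledges, loose, or selected;
\item the window and the class of each selected stack.
\end{itemize}
The types are determined by those of the special squares.
The class is constant on each connected set of quiet cells, and each maximal such set is adjacent to an active cell or is the whole plane.
So there are at most $C^{\nn{act}+\nn{sp}}$ plans.

\textit{The sweep.}
Given the plan and the seeds, generate a random set of horizontal rectangles as follows.
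First, in each row of each free cell, independently place at most one anchor, choosing each position with probability $p/(1+pd)$.
Then visit the trial sites after the seeds in lexicographic order, column by column, stopping in each lane at its terminal.
Skip a trial site if its slot meets a rectangle already placed.
Otherwise make a trial, which places a rectangle there if it succeeds.
The probability of success is $p_0=1-q^w$, with two exceptions.
\begin{enumerate}
\item A \textit{run} is a maximal sequence of trials at consecutive sites of a row.
If a run starts at distance more than $400$ from all active cells, use the hazard rates of $G$.
Then $j$ failures followed by a success have probability $pq^{wj}$ for $j<l$.
\item In any other run, suppose that the trial is in the window and in a lane of a pair, and that the other lane already has an anchor in the window.
Then use $p_1=1-q^{w+1}$.
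\end{enumerate}
Let $P_\rH(\omega)$ be the probability of producing exactly the horizontal part $\omega_\rH$ of $\omega$.

In this outcome, the slots of the failed trials make up exactly the charged set, because the slots of trial sites are disjoint.
A run of the first kind stays among quiet cells, far from all windows, and succeeds within $l$ steps.
So it contributes exactly $p$ for its rectangle and $q$ per charged site.
The other runs place at most $Ch\nn{act}$ rectangles, and $p_0=(1-e^{-\beta})p$.
Each lane of a pair has exactly one anchor in the window.
The later of the two is placed with probability $p_1$, after at most $\Delta$ failures under the second rule.
Finally, $(1+pd)^h\le e^{CM\log\beta}$.
Together, these facts give
\[
P_\rH(\omega)\ge p^{|\omega_\rH|}q^{\#\{\text{charged}\}}\,
e^{-\nn{act}-CM(\nn{led}+\nn{lo})\log\beta}\prod_{\text{pairs}}\frac{p_1}{p_0}q^{\Delta}.
\]

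\textit{The gain.}
The wasted sites given by Lem.~\ref{lem:stack} for different pairs are distinct, and they are far from the loose cells.
The sets $F^{++}$ have bounded overlap.
So
\[
\vac_\rH\ge\#\{\text{charged}\}-s^2\nn{wall}+cd\,\#\{\text{loose horizontal cells}\}+\sum_{\text{pairs}}(\Delta-s).
\]
In the resulting bound on $p^{|\omega_\rH|}q^{\vac_\rH}/P_\rH(\omega)$, the factors $q^\Delta$ cancel, and each pair contributes $q^{-s}p_0/p_1$.
We have $e^{\eps/(2w)}\le q^{-s}\le e^{\eps/w}$, and $p_0/p_1\to w/(w+1)$ as $\lambda\to0$.
Hence each pair contributes at most $e^{-1/(4w)}$.
Also $q^d\le e^{-c\beta}$.

The same argument applies to the vertical rectangles, with no seeds.
With~\eqref{eq:vac}, we obtain $p^{|\omega|}q^{\vac(\omega)}\le P_\rH(\omega)P_\rV(\omega)e^{\Sigma}$, where
\[
\Sigma=C\eps s\nn{wall}-c\eps s\nn{emp}-c\beta\nn{lo}-cM\nn{jam}+CM(\nn{led}+\nn{lo})\log\beta+\nn{act}.
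\]
Since $\beta\gg M\log\beta$, the terms in $\nn{lo}$ and $\nn{jam}$ total at most $-cM(\nn{lo}+\nn{jam})$.
By the last bound of Lem.~\ref{lem:count}, we can fix $\eps$ so that half of this absorbs the first term.
By~\eqref{eq:sp} and Lem.~\ref{lem:count},
\[
M\nn{act}+s\nn{sp}\le C\big(M\nn{lo}+M\nn{jam}+s\nn{emp}\big).
\]
The remaining positive terms are negligible, because $\nn{led}\le C\nn{sp}$, $s\gg M\log\beta$ and $M\gg1$.
So $\Sigma\le-c(M\nn{act}+s\nn{sp})$.
For a fixed plan, $\sum_\omega P_\rH(\omega)P_\rV(\omega)\le1$.
Summing over the plans completes the proof.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:peierls}}

\paragraph{Long pieces}
Partition $\Z^2$ into horizontal $L\times w$ \textbf{blocks}.
Call a block \textbf{flagged} if it meets a horizontal piece longer than $3L$.
A piece with length in $(kL,(k+1)L]$, $k\ge3$, meets at most $2(k+2)\le5(k-1)$ blocks.
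A block meets at most $2w$ horizontal envelopes longer than $3L$.
Given $\omega$, assign each of $n$ given blocks to the envelope that flags it, and use~\eqref{eq:piece} and the independence of the marks.
This shows that all $n$ blocks are flagged with probability at most $(8w\kappa^{1/5})^n\le e^{-Mn}$.

The \textbf{atoms} of a marked configuration are its active cells and flagged blocks, which we call \textit{thin}, and its special squares.
By~\eqref{eq:seed} and Lem.~\ref{lem:main}, the total weight of the filled contours with a given set of atoms is at most
\begin{equation}\label{eq:atoms}
\exp(-cM\nn{thin}-cs\nn{sp}).
\end{equation}

\paragraph{The atoms cover the support}
The \textbf{halo} of a horizontal thin atom is its enlargement by $5L$ horizontally and $5h$ vertically.
The halo of a square is its enlargement by $5L$.
Let $v$ be a site outside the envelopes, or in the first or last slot of one.
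Suppose that no special square is within $10l$ of $v$.
Then the squares near $v$ have a common type, say $\rH$, and no vertical envelope is within $9l$ of $v$.
If the horizontal cell of $v$ were quiet, the rectangles in the row of $v$ would be linked on both sides of $v$, contrary to its choice.
So this cell is active.

Each piece either has length at most $3L$ and contains such a site $v$, or is covered by flagged blocks.
Hence the halos cover $S$.
As $l\le C\beta s$, this gives
\begin{equation}\label{eq:size}
\|\gamma\|\le\beta^9(\nn{thin}+s\nn{sp}).
\end{equation}
Conversely, every halo meets $S$.
Indeed, a cell $F$ is not active if $F^+$ consists of core sites, and a square is not special if it and its neighbors do.

\paragraph{Summation}
Declare two potential atoms to be neighbors if they are thin, have the same orientation, and have halos at distance at most $1$, or if one of them is a square and their distance is at most $30L$.
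Suppose that the halos of a horizontal and a vertical atom touch.
These atoms are within $4l$ of squares of types $\rH$ and $\rV$, respectively.
Between those squares lies a special square, which is a neighbor of both atoms.
Since $S$ is connected, the set of atoms is therefore connected in this graph.

If $\partial D_\gamma$ meets $r$, then $r$ is within distance $1$ of both $S$ and a horizontal core.
By the same reasoning, $r$ is within distance $1$ of the halo of a horizontal atom or within $30L$ of a special square.
So the set of atoms contains one of at most $\beta^9$ given ones.

A thin atom has at most $\beta^9$ neighbors, and a square has at most $\beta^9s$.
By~\eqref{eq:size}, the factor $e^{101\alpha\|\gamma\|}$ only changes the constant $c$ in~\eqref{eq:atoms}.
Apply Lem.~\ref{lem:tree} with $f=e^{-cM}$, $g=1$ on thin atoms and $f=e^{-cs}$, $g=cs/2$ on squares.
Its hypothesis holds, because $fe^g\le e^{1-cM}$ is smaller than any fixed power of $1/\beta$.
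The sum in the proposition is therefore at most $\beta^9e^{1-cM}$.\qed

\section{Columnar order}\label{sec:col}

In this section, we prove Thm.~\ref{thm:col}.
By Prop.~\ref{prop:peierls}, Prop.~\ref{prop:ps} applies with $\delta=\beta^{-3}$.
By Lem.~\ref{lem:factor}, it yields laws $\nu^a$ on marked admissible families.

\paragraph{Construction}
Under $\nu^a$, all envelopes are finite.
Those of class other than $a$ lie inside hulls.
In a lane of class $a$, the contour consisting of a tail, $l$ vacant slots and a head is outermost with positive probability, by~\eqref{eq:corr}.
By mixing, it occurs infinitely often in both directions.
Let $\mu^a$ be the law obtained by filling the envelopes independently with conditioned renewal processes.

Call a law on marked configurations with finite strings \textbf{balanced} if replacing finitely many marked strings by others changes probabilities by the ratio of their weights.
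The weight here is $z$ per rectangle, times the probabilities of the marks.
Adding or removing a rectangle affects only the strings within distance $3l$ of it.
So the balanced laws are exactly the Gibbs measures with finite strings and independent marks.
For a box $V$, the filled version of $\nu^a_V$ has the required ratios for replacements inside $V$, because $p=zq^{lw}$.
The presence of a given finite marked envelope is a local event, so these identities pass to the limit.
Hence $\mu^a$ is a Gibbs measure.
The construction commutes with translations and transposition, which proves~(i).

\paragraph{One-point function}
Given an envelope with first anchor $x_0$ and last anchor $x_{j+1}$, the probability of anchors at $x_1<\dots<x_j$ is
\begin{equation}\label{eq:bridge}
\frac{\prod_{i=0}^{j}u(x_{i+1}-x_i)}{u(x_{j+1}-x_0)}.
\end{equation}
With probability at least $1-2\beta^{-3}$, a given site lies in a core of class $a$, and so at distance at least $L$ from both ends of its envelope.
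By Lem.~\ref{lem:renewal}, it is then covered with probability $(1+O(\kappa))l/m$.
Together with~\eqref{eq:m}, this proves~(ii).

\paragraph{Decay of correlations}
It suffices to treat the indicators that two given finite sets of rectangles are present.
Let their distance be $n$, which we take large.
By~\eqref{eq:bridge} and Lem.~\ref{lem:renewal}, their conditional covariance given the envelopes is exponentially small in $n$.
For the same reason, each conditional expectation is determined by the envelopes within distance $n/10$, up to an exponentially small error.
So~(iii) follows from Prop.~\ref{prop:ps}(b).

\paragraph{Classification}
Let $\mu$ be a periodic Gibbs measure.
A stretch of $l$ slots is vacant with conditional probability bounded below, given the configuration far from it.
So all strings are finite almost surely.
Mark them independently.
We claim that, for every site $v$,
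\begin{equation}\label{eq:large}
\mu(v\text{ lies in a defect component with more than $n$ sites})\le C'e^{-c'\sqrt n}.
\end{equation}

Let $\Lambda$ be a box of side $R$, and let $\Lambda'$ be its enlargement by $10L$.
Let $Y_n$ be the number of sites of $\Lambda$ in defect components with more than $n$ sites.
Multiply $W(\gamma)$ by $e^{\alpha\|\gamma\|}$ whenever $|S|>n$.
The new weights still satisfy (H1)--(H3), by Prop.~\ref{prop:peierls}.
Polymers with at most $n$ sites keep their weights, and the others have perimeter at least $\sqrt n/l$.
Comparing the two cluster expansions of $Z^a(\Lambda')$ by~\eqref{eq:kp1}, and writing $\nu=\nu^a_{\Lambda'^\circ}$, we get
\[
\nu\big(e^{\alpha Y_n/l}\big)\le\exp\big(C'R^2e^{-c'\sqrt n}\big).
\]

Next we isolate $\Lambda$.
Let $\Lambda^+$ be the smallest box of slots of class $a$ that contains the $2l$-neighborhood of $\Lambda$.
Let $\mathcal E$ be the following event: $\Lambda^+\setminus\Lambda$ meets no envelope, and outside $\Lambda^+$ there are only cores, except for a tail and a head of index $1$ abutting $\Lambda^+$ in each lane of class $a$ that meets it.
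Given $\mathcal E$, the rectangles in $\Lambda$ follow the finite-volume Gibbs distribution $\mu_\Lambda$ of rectangles contained in $\Lambda$, with independent marks.
If $\Xi_\Lambda$ is its partition function, the weight of $\mathcal E$ is at least $e^{-C'R}q^{|\Lambda|}\Xi_\Lambda$.
By~\eqref{eq:seed}, $Z^a(\Lambda')\le e^{C'R}q^{|\Lambda|}\Xi_\Lambda$.
So $\nu(\mathcal E)\ge e^{-C'R}$.

Let $\omega_\Lambda$ be the set of rectangles of $\omega$ contained in $\Lambda$.
By the DLR equations, its law under $\mu$ is at most $e^{C'R}\mu_\Lambda$.
Jensen's inequality now gives
\[
\mu\big(Y_n(\omega_\Lambda)\big)\le C'\big(R+R^2e^{-c'\sqrt n}\big).
\]
The strings of $\omega$ at distance more than $4l$ from $\Lambda^c$ are also strings of $\omega_\Lambda$, and we give them the same marks.
The event in~\eqref{eq:large} depends only on the marked strings within distance $n+l$ of $v$.
Strings are finite and $\mu$ is periodic, so the expectations of $Y_n(\omega)$ and $Y_n(\omega_\Lambda)$ differ by $o(R^2)$.
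Letting $R\to\infty$ proves~\eqref{eq:large}, with $C'$ depending also on the period.

By~\eqref{eq:large} and the Borel--Cantelli lemma, almost surely all defect components are finite and each site lies in finitely many hulls.
The complement of the maximal hulls is connected, so it carries a single label $a$.
Fix a box, and condition on $a$ and on the maximal hulls not contained in the box, together with their contents.
Since the law is balanced, the remaining contours have law $\nu^a_V$, where $V$ consists of the sites of the box at distance at least $2$ from those hulls.
As the box grows, $V\uparrow\Z^2$ almost surely.
So the law of the envelopes is a mixture of the $\nu^a$.
Given the envelopes, the fillings are independent conditioned renewal processes.
This proves~(iv).\qed

\section{Nematic order}\label{sec:nem}

In this section, we prove Thm.~\ref{thm:nem} by applying Prop.~\ref{prop:ps}(a) to a second contour model, with labels $\rH$ and $\rV$.
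Put $\eta=zl$ and $\xi=zl^2$, so that $\eta$ is small and $\xi/\log l$ is large.

Fix residues $i\ne j$ modulo $w$.
Let $\phi(r)$ be $1$ if $r$ has class $(\rH,i)$ or $(\rV,i)$, let it be $-1$ if $r$ has class $(\rH,j)$ or $(\rV,j)$, and let it be $0$ otherwise.
Give $r$ the fugacity $z_t(r)=ze^{t\phi(r)}$.
Here $t$ lies in a small complex disk about $0$, whose radius may depend on $l$ and $z$.

\paragraph{Contours}
The \textbf{pivot} of a rectangle is its anchor moved by $\lfloor l/2\rfloor$ along its axis.
Partition $\Z^2$ into squares of side $N=w\lfloor l/(4w)\rfloor\ge l/5$.
Perpendicular rectangles with pivots in the same or adjacent squares overlap.
As in~\cite{dg}, give each square a spin $\rH$, $\rV$ or $0$, with a factor $-1$ for spin $0$.
Require all rectangles with pivots in a square to have its spin as their orientation, so that spin $0$ allows none.
In any configuration, the sum over the spin of a square equals $1$.

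Keep the exclusion between perpendicular rectangles.
Write the exclusion between parallel ones as $\sum_{\mathcal B}(-1)^{|\mathcal B|}$, where $\mathcal B$ runs over the sets of overlapping parallel pairs, called \textbf{bonds}.
A \textbf{bundle} is the vertex set of a connected component of the bonds; it has at least two rectangles.

A square is \textbf{correct} if all squares within $10$ squares of it have the same nonzero spin.
The defect set is the union of the incorrect squares and the bundles.
Every other site is labeled by the spin of its square.
Such a site may or may not be the pivot of an unbonded rectangle $r$, with no constraint, which gives a factor $1+z_t(r)$.
The product $\Theta$ of these factors over a square is the same for all squares and both orientations, because $w$ divides $N$.
We divide by $\Theta$ for each square.

A defect component and the labels next to it determine the spins within $10$ squares of it.
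Perpendicular rectangles that overlap or touch have their pivots in one connected set of incorrect squares.
So the normalized sum factorizes over the defect components.
A contour records the spins and the bundles, and its weight is the normalized sum over the bonds and over the unbonded rectangles with pivots in its support.
Assumption (H1) holds, by transposition.
Assumption (H2) holds too: no square has two labels, and a labeled site can only be adjacent to incorrect squares and to bundles of its own orientation.

\paragraph{Peierls estimate}
Let $\tau(B)$ be the number of spanning trees of the overlap graph of a bundle $B$.
By Penrose's inequality~\cite{penrose}, the sum of $(-1)^{|\mathcal B|}$ over its connected spanning subgraphs has modulus at most $\tau(B)$.

Call a square of spin $0$, or a pair of adjacent squares with spins $\rH$ and $\rV$, a \textit{flaw}.
Every incorrect square is within $10$ squares of a flaw.
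So a contour with $n$ incorrect squares has at least $cn$ disjoint flaws.
Each flaw contains a square without pivots, which costs $|\Theta|^{-1}\le e^{-c\xi}$.
For small $t$, the sum over unbonded rectangles in any other incorrect square is at most $2|\Theta|$, even with absolute values.
In correct squares this sum cancels the normalization, except at the pivots of the bundles.
Hence we may take
\[
\bar W(\gamma)=e^{-c\xi n}\prod_B(4z)^{|B|}\tau(B).
\]

Let $\alpha=c_1\eta$, where $c_1=c_1(w)$ is small.
Apply Lem.~\ref{lem:tree} to the squares and bundles.
Two of them are neighbors if they overlap or touch and are not perpendicular bundles.
For a square, take $f=3e^{-c\xi}e^{100\alpha N^2/l}\le e^{-c\xi/2}$ and $g=c\xi/4$; the factor $3$ counts its spin.
For a bundle, take $f=(4ze^{100\alpha w})^{|B|}\tau(B)$ and $g=|B|$.
A rectangle overlaps at most $4wl$ parallel ones, so Cayley's formula gives
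\[
\sum_{B\ni r}f(B)e^{g(B)}\le\sum_{n\ge2}(Cz)^n\frac{n^{n-2}}{(n-1)!}(4wl)^{n-1}\le Cz\eta.
\]
Thus the sum of $fe^g$ over the neighbors of a bundle is at most $C(\eta^2+e^{-c\xi/4})|B|$.
For a square it is at most $C(\xi\eta+e^{-c\xi/4})$.
The lemma applies.
If $\partial D_\gamma$ meets an $a$-rectangle $r$, then $r$ meets or touches an incorrect square or a bundle parallel to $r$.
So the sum in (H3) is at most $C(\eta^2+e^{-c\xi/4})$.
This is at most $\delta_0\alpha$, because $1/l\le\eta\le c$ and $\xi\ge C\log l$.

\paragraph{Orientational order}
Summing back over the spins and bonds shows that, for real $t$, $Z^a(U)$ is the normalized partition function of a gas with positive weights.
This gas differs from the hard rectangle gas only near the boundary.
There, rectangles perpendicular to $a$ are forbidden, and parallel rectangles exclude each other only if both lie in $U^\circ$.

Take $t=0$, $a=\rH$ and a large box $U$.
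Let $r$ be a vertical rectangle with pivot in the square $Q$.
In every term in which $r$ is present, $Q$ has spin $\rV$, so it lies in the hull $D$ of an outermost contour $\gamma$.
If the pivot is in the support, the bound by $\bar W(\gamma)$ still holds when $r$ is required to be present.
If it is in a component $K$, the requirement multiplies $Z^{a(K)}(K)$ by a probability.
So the inside of $D$ contributes at most $\bar\zeta^a(D)Z^a(D)$.

The sum over the outside of $D$, multiplied by $Z^a(D)$, is the partition function of the polymers that are compatible with $D$ and do not contain it.
By~\eqref{eq:kp1} and~\eqref{eq:kp2}, its ratio to $Z^a(U)$ has modulus at most $e^{\alpha\per_a(D)+2}$.
Since $\per_a(D)\ge2N$, the probability of $r$ is at most
\[
\sum_{D\supset Q}\bar\zeta^a(D)e^{\alpha\per_a(D)+2}\le Ce^{-4\alpha N}\le Ce^{-c\xi}\le l^{-10}.
\]
Taking a subsequential limit and averaging over translations gives a translation-invariant Gibbs measure with the same bound.
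In it, a horizontal rectangle $r'$ is present with probability
\[
z\,\mu(\text{no rectangle meets }r')\ge z(1-4wlz-4l^2\cdot l^{-10})\ge z/2.
\]
This proves~(i).

\paragraph{Absence of columnar order}
Let $\psi(t)$ be the pressure at fugacities $z_t$, for real $t$.
Over boxes $U$, the functions $|U|^{-1}\log Z^\rH(U)$ are analytic in $t$, and they are uniformly bounded by~\eqref{eq:kp1}.
For real $t$ they converge to $\psi(t)-N^{-2}\log\Theta$.
By Vitali's theorem, $\psi$ is analytic at $0$.
A point reflection of $\Z^2$ exchanges the residues $i$ and $j$ in both orientations, so $\psi$ is even and $\psi'(0)=0$.

Let $\mu$ be a periodic Gibbs measure at $t=0$.
By the DLR equations and Jensen's inequality, the mean of $\sum_{r\in\omega}\phi(r)$ per site is a subgradient of $\psi$ at $0$.
It therefore vanishes, that is,
\[
\theta_\mu(\rH,i)+\theta_\mu(\rV,i)=\theta_\mu(\rH,j)+\theta_\mu(\rV,j).
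\]
Apply this to the average of $w$ consecutive horizontal translates of $\mu$.
The vertical terms become equal and the horizontal ones are unchanged, so $\theta_\mu(\rH,i)=\theta_\mu(\rH,j)$.
The vertical case is the same.
This proves~(ii).\qed

\appendix

\section{Constants and parameters}

The table lists the parameters of Secs.~\ref{sec:rep}--\ref{sec:col}.
The constants are chosen in the order $w$, $\eps$, $\beta_0$.

\begin{center}
\begin{tabular}{lll}
\toprule
\textbf{Parameter} & \textbf{Value} & \textbf{Role}\\
\midrule
$\lambda$ & $\beta/l$ & inverse length of a typical gap\\
$p,\ q$ & $ze^{-\beta},\ e^{-\lambda/w}$ & weights of a rectangle and of a vacant site\\
$L,\ \kappa$ & $\lceil\beta^3\rceil l,\ e^{-\sqrt\beta}$ & length unit and ratio of the marks\\
$M$ & $\lceil\log^2\beta\rceil$ & number of lanes in a cell\\
$d,\ h$ & $\lfloor l/20\rfloor,\ Mw$ & sides of a cell\\
$s$ & $\lfloor\eps/\lambda\rfloor$ & side of a square\\
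$\alpha,\ \delta$ & $\beta^{-10},\ \beta^{-3}$ & parameters in (H3)\\
\bottomrule
\end{tabular}
\end{center}

\end{document}
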